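\documentclass[11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\sha}{\mathord}{mcy}{"58}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tor}{\mathrm{tor}}
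\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Annihilators of Selmer groups over ring class fields]{Annihilators of Selmer groups of elliptic curves\\ over ring class fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve and let $L$ be a ring class field of an imaginary quadratic field $K$, unramified at the bad primes of $E$. Thaine and Rubin showed that cyclotomic units give rise to annihilators of class groups. We prove the counterpart of their theorem for Heegner points: there is an absolute constant $C$ such that $C\varphi(y)$ annihilates $\sha(E/L)$ for every Heegner point $y\in E(L)$ and every equivariant map $\varphi:E(L)\to\Z[\Gal(L/K)]$. The constant does not depend on $E$, $K$ or $L$, and no prime is excluded. As an application, we show that the torsion submodules of the dual anticyclotomic plus and minus Selmer groups, finite submodules included, are annihilated by an ideal of Heegner points. This needs no hypothesis on the Galois image.
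\end{abstract}

\maketitle

\section{Introduction}

A characteristic ideal measures the size of an Iwasawa module, but it ignores finite submodules, and so it need not annihilate the module. This is one of the main reasons for asking whether a dual Selmer group has nonzero finite submodules. For class groups one can bypass the question. If $F$ is a real abelian field with group $G$, then by work of Thaine \cite{Tha} and Rubin \cite{Rub} the image of a cyclotomic unit under any equivariant map $\cO_F^\times\to\Z[G]$ annihilates the class group of $F$, up to a small power of $2$. This holds at finite level and at all primes simultaneously.

For an elliptic curve over a ring class field $L$ of an imaginary quadratic field $K$, the role of cyclotomic units is played by Heegner points. Kolyvagin \cite{Kol} bounded the Shafarevich--Tate group over $K$ by the index of a Heegner point. Bertolini--Darmon \cite{BD} and Nekov\'a\v{r} \cite{Nek} extended his descent to $L$, one character at a time, which loses information at the primes dividing $[L:K]$. In \cite{Ber94} and \cite{Ber95}, Bertolini constructed annihilators in the anticyclotomic $\Z_p$-extension for suitable ordinary $p$, modulo $p$ or up to a finite error. He studied finite submodules in \cite{Ber01} in order to sharpen these results.

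Hatley, Lei and Vigni \cite{HLV} carried the study of finite submodules over to the plus and minus Selmer groups of supersingular elliptic curves, and they raised the problem of finding annihilators in that setting. There is by now a large literature on characteristic and Fitting ideals of anticyclotomic Selmer groups (see, e.g., \cite{How}, \cite{LV}, \cite{CW} and the recent preprints \cite{DLV}, \cite{CS}). It treats one prime $p$ at a time, under hypotheses on $E[p]$ and on the reduction of $E$ at $p$.

In this paper we prove the analogue for Heegner points of the theorem of Thaine and Rubin. It is a statement over the integral group ring. It covers $p=2$, Eisenstein primes, primes of bad reduction and primes dividing $[L:K]$, and the only loss is a constant that is the same for all elliptic curves over $\Q$. The proof needs no information about finite submodules.

\subsection{Setup and notation}

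Let $E/\Q$ be an elliptic curve of conductor $N$ and let $K$ be an imaginary quadratic field. Write $K[c]$ for the ring class field of $K$ of conductor $c$, and $K[\infty]$ for the union of these fields. Fix a complex conjugation $\tau\in G_\Q$. It acts on $\Gal(K[\infty]/K)$ by inversion.

The letter $L$ denotes a finite extension of $K$ inside $K[\infty]$. We put $G:=\Gal(L/K)$, and $\iota$ is the involution $g\mapsto g^{-1}$ of any group ring of $G$. For $M\geq1$, the usual Selmer group in $H^1(L,E[M])$ is $\Sel_M(E/L)$, and $\delta$ is the Kummer map. Finally, $\cH(L)\subset E(L)$ is the $\Z[G]$-module generated by the traces of Heegner points of all conductors, on $X_0(N)$ or on Shimura curves (Definition \ref{def:heeg}).

\subsection{Hypotheses}

The main theorem has one hypothesis.
\begin{itemize}[leftmargin=1.8cm]
\item[\textbf{(Unr)}] The extension $L/\Q$ is unramified at the primes dividing $N$.
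\end{itemize}
This holds if $L\subset K[c]$ and both $c$ and the discriminant of $K$ are prime to $N$. The next hypotheses are taken from \cite{HLV} and appear only in Section \ref{sec:app}. In them $K_\infty$ is the anticyclotomic $\Z_p$-extension of $K$.
\begin{itemize}[leftmargin=1.8cm]
\item[\textbf{(Heeg)}] The prime $p$ is odd, $p\nmid N$ and $a_p(E)=0$. All primes dividing $Np$ split in $K$, and the primes above $p$ are totally ramified in $K_\infty/K$.
\item[\textbf{(Tam)}] No Tamagawa number of $E/\Q$ is divisible by $p$.
\end{itemize}

\subsection{Main results}

Our main result (Theorem \ref{thm:main}) says that a Heegner point is proportional to every Selmer class, with coefficients in the group ring.

\begin{theorem}\label{thm:A}
There is an integer $C\geq1$ with the following property. For all $E$, $K$ and $L$ satisfying \textup{\textbf{(Unr)}}, all $M\geq1$ and every $G$-equivariant map $f:\Sel_M(E/L)\to(\Z/M\Z)[G]$,
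\[
C\bigl(f(\delta y)\,s-f(s)\,\delta y\bigr)=0\qquad\text{for all $y\in\cH(L)$ and $s\in\Sel_M(E/L)$.}
\]
Consequently, $C\varphi(y)$ annihilates $\sha(E/L)$ for all $y\in\cH(L)$ and $\varphi\in\Hom_G\bigl(E(L),\Z[G]\bigr)$.
\end{theorem}

All prime factors of $C$ are at most $163$. For a given $E$, one may remove from $C$ the odd primes $p$ for which $G_\Q\to\operatorname{Aut}(E[p])$ is surjective. We do not assume that $\sha(E/L)$ is finite. A special case has the same form as Thaine's theorem: if $\Z[G]y$ is free of rank one, then
\[
C\cdot\operatorname{Ann}_{\Z[G]}\bigl(E(L)/\Z[G]y\bigr)\subset\operatorname{Ann}_{\Z[G]}\bigl(\sha(E/L)\bigr).
\]

Next let $\Lambda:=\Z_p[\![\Gal(K_\infty/K)]\!]$, and let $\cX^\pm$ be the Pontryagin dual of the plus/minus Selmer group of $E$ over $K_\infty$. Heegner points define a $\Lambda$-linear map $\kappa^\pm:\cX^\pm\to\Lambda$, whose image we call $\fh^\pm$. The following result (Theorem \ref{thm:pm}) addresses the problem posed in \cite[\S1.4]{HLV}.

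\begin{theorem}\label{thm:B}
Assume \textup{\textbf{(Heeg)}} and \textup{\textbf{(Tam)}}. Then $\fh^\pm\neq0$, the sequence
\[
0\longrightarrow\cX^\pm_\tor\longrightarrow\cX^\pm\xrightarrow{\ \kappa^\pm\ }\fh^\pm\longrightarrow0
\]
is exact, and $\fh^\pm$ annihilates $\cX^\pm_\tor$.
\end{theorem}

Curves with complex multiplication and the prime $p=3$ are allowed. We also treat ordinary primes (Theorem \ref{thm:ord}), and we bound the Iwasawa invariants of a curve by the Heegner points of any curve congruent to it (Corollary \ref{cor:cong}).

\begin{remark}
The derived classes that we use are Kolyvagin's, as presented in \cite{Gro} and \cite{McC}, and we use global duality as in \cite{MR04}. The usual descent splits the Selmer group into eigenspaces for $\tau$ and then into cyclic groups. Neither step is compatible with the action of $G$. We decompose the \emph{functionals} on the Selmer group instead, and prove one bilinear identity with two auxiliary primes (Theorem \ref{thm:key}). This identity is what one would expect from a presentation of the Selmer group by an alternating matrix, in the spirit of \cite{MR05}. The constant is uniform because of theorems of Serre, Mazur and Arai on Galois images; compare Lombardo--Tronto \cite{LT} for similar uniform bounds over $\Q$.
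\end{remark}

\subsection{Future directions}

We construct annihilators, but we do not determine the full annihilator of $\sha(E/L)$. Theorem \ref{thm:A} says nothing at a character where all Heegner points vanish, and we have not computed $C$. It would be interesting to treat such characters with derived Heegner classes, and to prove a similar statement at all primes for the theta elements of the definite case.

\section{Galois images over ring class fields}

Let $p$ be any prime and let $T$ be the $p$-adic Tate module of $E$. Write $\rho$ and $\bar\rho$ for the representations of $G_\Q$ on $T$ and $E[p]$.

\begin{definition}
A power $b$ of $p$ is \emph{adequate} for $(E,L)$ if
\begin{enumerate}[label=(\alph*)]
\item $\rho(G_{K[\infty]})$ contains a scalar $a$ such that $a-1$ divides $b$ in $\Z_p$;
\item the $\Z_p$-span of $\rho(G_L)$ contains $b\End(T)$.
\end{enumerate}
\end{definition}

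By (a), an adequate $b$ annihilates $E(K[\infty])[p^\infty]$.

\begin{lemma}\label{lem:one}
If $\bar\rho(G_{K[\infty]})$ contains a scalar other than $1$ and $\bar\rho|_{G_L}$ is absolutely irreducible, then $b=1$ is adequate.
\end{lemma}

\begin{proof}
If $\bar\rho(z)$ is a scalar, then the powers $\rho(z)^{p^k}$ converge to its Teichm\"uller lift. This gives (a). Condition (b) follows from Burnside's theorem and Nakayama's lemma.
\end{proof}

\begin{proposition}\label{prop:image}
For every $p$ there is a power $b_p$ of $p$ that is adequate for all $E$, $K$, $L$ satisfying \textup{\textbf{(Unr)}}. One can take $b_p=1$ for $p>163$. If $p$ is odd and $\bar\rho$ is surjective, then $1$ is adequate for $(E,L)$.
\end{proposition}

\begin{proof}
We use two general facts. First, $G_{K[\infty]}$ contains the commutator subgroup of $G_K$, and so the second derived subgroup of $G_\Q$. Second, if $a$ is a scalar in $\rho(G_\Q)$, then $a^2\in\rho(G_{K[\infty]})$, and likewise for $\bar\rho$. Indeed, every element of $\Gal(K[\infty]/\Q)$ is conjugate to its inverse, so a central element of any quotient of this group has order at most $2$.

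Suppose that $p$ is odd and that $\bar\rho$ is surjective. The second derived subgroup of $\GL_2(\F_p)$ is $\SL_2(\F_p)$ for $p\geq5$ and is the quaternion group for $p=3$. So Lemma \ref{lem:one} applies.

Suppose that $p>163$ and that $\bar\rho$ is not surjective. By Mazur \cite{Maz}, $\bar\rho$ is irreducible. By Serre \cite[\S8.4]{Ser81}, the projective image of inertia at $p$ has an element of order greater than $5$. The classification of subgroups of $\GL_2(\F_p)$ (see \cite[\S2]{Ser72}) then shows that the image of $\bar\rho$ lies in the normalizer of a Cartan subgroup, and not in the Cartan subgroup itself. Let $k$ be the corresponding quadratic field. The image of inertia at $p$ has order prime to $p$, hence is cyclic. Elements of the normalizer outside the Cartan subgroup have projective order $2$, so $k$ is unramified at $p$. Thus $k$ is ramified at a prime dividing $N$, and by \textbf{(Unr)} some $j\in G_L$ is nontrivial on $k$.

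Write $t\mapsto\bar t$ for conjugation by $\bar\rho(j)$ on the Cartan subgroup. For $t\in\bar\rho(G_k)$, the element $t\bar t$ is the scalar $\det t$. Hence $\bar\rho(G_{K[\infty]})$ contains all fourth powers in $\F_p^\times$. It also contains the commutators $(t/\bar t)^2$, since $t^2$ and $\bar\rho(j)$ lie in $\bar\rho(G_K)$. If $t$ has projective order greater than $5$, then $(t/\bar t)^2$ is not scalar, and together with $\bar\rho(j)$ it acts absolutely irreducibly. Again Lemma \ref{lem:one} applies.

It remains to treat one fixed $p$. By Arai \cite{Ara}, there is an $r$, depending only on $p$, such that $\rho(G_\Q)\supset1+p^r\End(T)$ for every $E/\Q$ without complex multiplication. The second derived subgroup of $1+p^r\End(T)$ is open in $\SL_2(\Z_p)$, so the two general facts give (a) and (b) with a $b$ that depends only on $p$.

A curve with complex multiplication becomes, over its CM field $k$, a twist of one of finitely many curves by a character of order dividing $12$. Let $\cO$ be its endomorphism ring tensored with $\Z_p$. Then $\rho(G_k)\supset1+p^r\cO$, with $r$ depending only on $p$, which gives (a). The field $k$ is ramified at a prime dividing $N$, so we can choose $j$ as before. The elements $(t/\bar t)^2$, for $t\in1+p^r\cO$, lie in $\rho(G_L)$ and span a subring of $\cO$ of bounded index. The index of $\cO+\cO\rho(j)$ in $\End(T)$ depends only on $\cO$. This gives (b).
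\end{proof}

\section{Selmer groups and Kolyvagin primes}\label{sec:selmer}

Fix a prime $p$, a power $M$ of $p$, and a $b$ that is adequate for $(E,L)$. Put
\[
A:=E[M],\qquad R:=(\Z/M\Z)[G].
\]
A choice of primitive $M$-th root of unity turns the Weil pairing into a pairing $(\cdot,\cdot):A\times A\to\Z/M\Z$. It satisfies $(\tau P,Q)=-(P,\tau Q)$. We extend it to $A\otimes R$ by
\[
[P\otimes r,\,Q\otimes r']:=(P,Q)\,r\,r'^{\iota},
\]
and we let $\tau$ act on $A\otimes R$ through the first factor only. For $\eps=\pm1$, let $e_\eps\in A$ be the image of a generator of $T^{\tau=\eps}$. Then $(e_\eps,e_{-\eps})$ divides $2$ in $\Z/M\Z$.

\subsection{Functionals}\label{ss:functionals}

A \emph{functional} on a finite $R$-module $V$ is an $R$-linear map $V\to R$. Functionals correspond bijectively to homomorphisms $\alpha:V\to\Z/M\Z$, by
\begin{equation}\label{eq:functional}
f(x)=\sum_{g\in G}\alpha(gx)\,g^{-1}.
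\end{equation}
Hence functionals separate the points of $V$, and a functional on a submodule extends to $V$.

Suppose that the action of $G$ on $V$ extends to $\Gal(L/\Q)$. We say that $f$ has \emph{sign} $\eps$ if $f(\tau x)=\eps f(x)^\iota$ for all $x$, or equivalently if $\alpha\circ\tau=\eps\alpha$. For any functional $f$, the map $f_\eps(x):=f(x)+\eps f(\tau x)^\iota$ is a functional of sign $\eps$, and $f_1+f_{-1}=2f$.

\subsection{Selmer structures}

A \emph{self-dual Selmer structure} is a $\Gal(L/\Q)$-stable family of subgroups of the groups $H^1(L_v,A)$ with two properties. Each subgroup is its own orthogonal complement under the local Tate pairing, and for $v\nmid Np$ it is the unramified subgroup. The images of the local Kummer maps are an example.

Fix such a structure, and let $\cS\subset H^1(L,A)$ be its Selmer group. For an integer $\nu$, let $\cS^\nu$ be the group obtained by dropping the conditions at the primes dividing $\nu$. These are finite $\Gal(L/\Q)$-modules.

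\subsection{Kolyvagin primes}

Let $\Sigma$ be a positive integer divisible by $Np$ and by the primes that ramify in $L/\Q$. Let $F_\Sigma$ be the field obtained from $L(A)$ by adjoining the $M$-th roots of all elements of $\cO_K[1/\Sigma]^\times$. It is a finite Galois extension of $\Q$.

\begin{definition}
A \emph{Kolyvagin prime} (for $\Sigma$) is a prime $\ell\nmid\Sigma$, together with a place of $\bar\Q$ above $\ell$ and a Frobenius element $\phi_\ell\in G_\Q$ at that place which acts on $F_\Sigma$ as $\tau$.
\end{definition}

Such an $\ell$ is inert in $K$, and $M$ divides both $\ell+1$ and $a_\ell:=a_\ell(E)$. The prime $\lambda=\ell\cO_K$ splits completely in $F_\Sigma$. In particular the decomposition group $G_{K_\lambda}$ lies in $G_L$ and acts trivially on $A$, so each $x\in H^1(L,A)$ restricts to a homomorphism $G_{K_\lambda}\to A$.

Let $\sigma_\ell$ be an element of inertia that generates tame inertia modulo $M$-th powers. If $x'$ is unramified, then the local Tate pairing of $x$ and $x'$ at the chosen place is a fixed unit times $\bigl(x(\sigma_\ell),x'(\phi_\ell^2)\bigr)$. We choose $\sigma_\ell$ so that this unit is $1$. Define $R$-linear maps with values in $A\otimes R$ by
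\[
\partial_\ell x:=\sum_{g\in G}(gx)(\sigma_\ell)\otimes g^{-1},\qquad u_\ell x:=\sum_{g\in G}(gx)(\phi_\ell^2)\otimes g^{-1}.
\]
We apply $u_\ell$ only to classes that are unramified above $\ell$.

\begin{lemma}\label{lem:duality}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $\nu$ and $\nu'$ be coprime products of Kolyvagin primes. For $x\in\cS^\nu$ and $x'\in\cS^{\nu'}$,
\[
\sum_{\ell\mid\nu}[\partial_\ell x,u_\ell x']=\sum_{\ell\mid\nu'}[u_\ell x,\partial_\ell x'].
\]
\item If $\xi\in A\otimes R$ satisfies $[\xi,u_\ell s]=0$ for all $s\in\cS$, then $\xi=\partial_\ell t$ for some $t\in\cS^\ell$.
\item The functional $x\mapsto[\partial_\ell x,e_\eps\otimes1]$ on $\cS^\ell$ has sign $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $G$ permutes the primes of $L$ above $\ell$ simply transitively. So if $x'$ is unramified above $\ell$, the coefficient of $g^{-1}$ in $[\partial_\ell x,u_\ell x']$ is the sum of the local pairings of $gx$ and $x'$ at these primes. The local pairings are symmetric and the Weil pairing is alternating. Hence, if instead $x$ is unramified, the same sum is the coefficient of $g^{-1}$ in $-[u_\ell x,\partial_\ell x']$. Part (a) is now the global reciprocity law.

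The map $\partial_\ell$ identifies $\bigoplus_{v\mid\ell}H^1(L_v,A)/H^1_{\mathrm{ur}}(L_v,A)$ with $A\otimes R$. By Poitou--Tate duality \cite[Theorem 2.3.4]{MR04}, the image of $\cS^\ell$ in this group is the orthogonal complement of the image of $\cS$. This is (b).

Finally, $\phi_\ell$ acts as $\tau$ on $A$ and on $H^1(L,A)$, and it acts on tame inertia by $\ell\equiv-1\pmod M$. Therefore $(g\tau x)(\sigma_\ell)=(\tau g^{-1}x)(\sigma_\ell)=-\tau\cdot(g^{-1}x)(\sigma_\ell)$. As $(-\tau P,e_\eps)=\eps(P,e_\eps)$, we get (c).
\end{proof}

The next lemma realizes a pair of functionals as a localization map. Put $\beta:=2b^3$.

\begin{lemma}\label{lem:cheb}
Let $V\subset H^1(L,A)$ be a finite $\Gal(L/\Q)$-submodule. Let $f$ and $f'$ be functionals on $V$ of signs $\eps$ and $-\eps$. There are infinitely many Kolyvagin primes $\ell$ such that $V$ is unramified above $\ell$ and
\[
u_\ell x=\beta\bigl(e_\eps\otimes f(x)+e_{-\eps}\otimes f'(x)\bigr)\qquad\text{for all $x\in V$.}
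\]
\end{lemma}

\begin{proof}
Choose $z\in G_L$ acting on $T$ as a scalar $a$ with $(a-1)\mid b$. Evaluation of cocycles gives a $G_L$-equivariant homomorphism $G_{L(A)}\to\Hom(V,A)$. Let $W$ be its image, and let $V_0\subset V$ be the common kernel of the elements of $W$. Then $V_0\subset H^1(L(A)/L,A)$, which is killed by $a-1$ by Sah's lemma. An $\End(A)$-submodule of $\Hom(V,A)$ is determined by its common kernel, so
\[
\End(A)\cdot W=\Hom(V/V_0,A)\supset b\Hom(V,A).
\]
Since $W$ is $G_L$-stable and $b$ is adequate, $W\supset b^2\Hom(V,A)$.

Let $h_0\in G_{L(A)}$ have image $\xi\in W$. By Kummer theory, $z$ acts on $\Gal(F_\Sigma/L(A))$ as $\det\rho(z)=a^2$. Choose an integer $n\equiv a^2\pmod M$. Then $zh_0z^{-1}h_0^{-n}$ lies in $G_{F_\Sigma}$ and has image $a(1-a)\xi$. Thus the image of $G_{F_\Sigma}$ contains $b^3\Hom(V,A)$.

Let $\alpha,\alpha'$ correspond to $f,f'$ as in \eqref{eq:functional}. We can now choose $h\in G_{F_\Sigma}$ with
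\[
x(h)=b^3\bigl(\alpha(x)e_\eps+\alpha'(x)e_{-\eps}\bigr)\qquad\text{for all $x\in V$.}
\]
The signs of $f$ and $f'$ give $x(\tau h\tau)=\tau\cdot(\tau x)(h)=x(h)$. The extension of $F_\Sigma$ cut out by $V$ is finite and Galois over $\Q$. By Chebotarev's theorem, infinitely many primes $\ell$ are unramified in it and have a Frobenius element $\phi_\ell$ acting on it as $\tau h$. These are Kolyvagin primes, and $x(\phi_\ell^2)=x(\tau h\tau)+x(h)=2x(h)$. Applying this to all conjugates $gx$ proves the lemma.
\end{proof}

\section{Heegner points and derived classes}

\subsection{Heegner points}

\begin{definition}\label{def:heeg}
Let $c\geq2$. A \emph{Heegner system} of conductor $c$ is a family of points $y_\nu\in E(K[c\nu])$. Here $\nu$ runs over the square-free products of primes that are inert in $K$ and lie outside some finite set containing the divisors of $Nc$. For $\ell\mid\nu$ we require that
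\begin{enumerate}[label=(\alph*)]
\item $\Tr_{K[c\nu]/K[c\nu/\ell]}\,y_\nu=a_\ell\,y_{\nu/\ell}$;
\item $y_\nu\equiv\Fr_\ell(y_{\nu/\ell})$ modulo every place above $\ell$, where $\Fr_\ell$ is the Frobenius endomorphism of the reduction of $E$.
\end{enumerate}
We let $\cH(L)\subset E(L)$ be the group generated by the points $\Tr_{K[c]/K[c]\cap L}\,y_1$, for all Heegner systems of all conductors.
\end{definition}

A conjugate of a Heegner system by an element of $G_K$ is again one, so $\cH(L)$ is a $\Z[G]$-module. The image in $E$ of a point with complex multiplication by $K$, on $X_0(N)$ or on a Shimura curve attached to an Eichler order, is the first term of a Heegner system. See \cite[Proposition 3.7]{Gro} and \cite[\S4]{Nek}. A point of conductor $1$ is regarded as a point of $E(K[c])$ for some $c\geq2$.

The condition $c\geq2$ ensures that the order of conductor $c$ has only the units $\pm1$. By class field theory,
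\begin{equation}\label{eq:cft}
\Gal(K[c\nu]/K[c])=\prod_{\ell\mid\nu}(\cO_K/\ell)^\times/\F_\ell^\times,
\end{equation}
and the factor at $\ell$, which is cyclic of order $\ell+1$, is the inertia group at $\ell$.

\subsection{Derived classes}

We keep the notation of Section \ref{sec:selmer}.

\begin{definition}\label{def:derivable}
A class $\kappa_1\in\cS$ is \emph{derivable} if there is a $\Sigma$ with the following property. For any two Kolyvagin primes $\ell_1\neq\ell_2$ there are classes $\kappa_\nu\in\cS^\nu$, for $\nu\in\{\ell_1,\ell_2,\ell_1\ell_2\}$, such that
\begin{equation}\label{eq:fs}
(g\kappa_\nu)(\sigma_\ell)=\tau\cdot(g\kappa_{\nu/\ell})(\phi_\ell^2)\qquad\text{for all $\ell\mid\nu$ and $g\in G_K$.}
\end{equation}
\end{definition}

Relation \eqref{eq:fs} says that $\partial_\ell\kappa_\nu=\tau u_\ell\kappa_{\nu/\ell}$. A Kolyvagin prime for a multiple of $\Sigma$ is one for $\Sigma$, so the derivable classes form an $R$-submodule of $\cS$.

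The next proposition is Kolyvagin's construction. Our definition of Kolyvagin primes makes the bad primes split in the auxiliary fields, and this is why no Tamagawa numbers appear.

\begin{proposition}\label{prop:derived}
Let $(y_\nu)$ be a Heegner system of conductor $c$, and let $K\subset L'\subset K[c]$. Let $\Sigma$ be divisible by all the primes excluded from the system, and let $\ell_1\neq\ell_2$ be Kolyvagin primes. There are classes $d_\nu\in H^1(L',A)$, for $\nu\mid\ell_1\ell_2$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $d_1=\delta\bigl(b\Tr_{K[c]/L'}y_1\bigr)$, and $d_\nu$ lies in the local Kummer image at every $v\nmid\nu$.
\item The classes $d_\nu$ satisfy \eqref{eq:fs}.
\item Suppose that $\eta\in\Z[\Gal(K[\infty]/K)]$ kills every $y_\nu$. Then $\eta d_\nu=0$. If moreover $\eta$ is supported on the decomposition group of a prime $v\mid p$, then $d_\nu$ is locally at $v$ the Kummer image of a point killed by $\eta$.
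\end{enumerate}
\end{proposition}

\begin{proof}
Let $K(\ell)$ be the extension of $K[c]$ of degree $M$ inside $K[c\ell]$, and let $K(\nu)$ be the compositum of $K[c]$ and the $K(\ell)$ with $\ell\mid\nu$. Let $w$ be a prime of $K[c]$ dividing $\Sigma$. Under \eqref{eq:cft}, its decomposition group consists of classes of elements of $\cO_K[1/\Sigma]^\times$. These are $M$-th powers modulo each Kolyvagin prime. Hence $w$ splits completely in $K(\nu)$.

Put
\[
y'_\nu:=\Tr_{K[c\nu]/K(\nu)}y_\nu,\qquad D_\nu:=\prod_{\ell\mid\nu}\sum_{i=0}^{M-1}i\sigma_\ell^i,\qquad P_\nu:=D_\nu y'_\nu.
\]
For $\ell\mid\nu$, the trace relation gives $(\sigma_\ell-1)P_\nu=MQ_{\sigma_\ell}$, where
\[
Q_{\sigma_\ell}:=D_{\nu/\ell}\,y'_\nu-\frac{a_\ell}{M}P_{\nu/\ell}.
\]
So for every $g\in G_{K[c]}$ there is a point $Q_g\in E(K(\nu))$ with $MQ_g=(g-1)P_\nu$. The point $bQ_g$ does not depend on the choice, because $b$ kills $E(K(\nu))[M]$. Choose $\tilde P_\nu$ with $M\tilde P_\nu=P_\nu$. Then
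\[
g\longmapsto b\bigl((g-1)\tilde P_\nu-Q_g\bigr)
\]
is a cocycle with values in $A$. Let $c_\nu\in H^1(K[c],A)$ be its class, and let $d_\nu$ be the corestriction of $c_\nu$ to $L'$.

At a prime $w\mid\Sigma$ the point $P_\nu$ is locally rational, and $c_\nu$ is the Kummer image of $bP_\nu$. At a prime $w\nmid\Sigma\nu$ the extension $K(\nu)(\tilde P_\nu)/K[c]$ is unramified, so $c_\nu$ is unramified. Corestriction preserves the Kummer images, and (a) follows.

The class $c_\nu$ depends additively and $G_K$-equivariantly on $P_\nu$. At $v\mid p$, the class $d_\nu$ is the Kummer image of a sum of local traces of conjugates of $bP_\nu$. These two remarks give (c).

For (b), reduce modulo the chosen place above $\ell$. Reduction is injective on $A$, and $\sigma_\ell$ acts trivially on reductions. The congruence relation gives $y'_\nu\equiv\frac{\ell+1}{M}\Fr_\ell(y'_{\nu/\ell})$, and the same holds for all conjugates. Hence
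\[
c_\nu(\sigma_\ell)\equiv-bQ_{\sigma_\ell}\equiv b\bigl(a_\ell-(\ell+1)\Fr_\ell\bigr)\tilde P_{\nu/\ell}.
\]
From $\Fr_\ell^2-a_\ell\Fr_\ell+\ell=0$ we get $\Fr_\ell\bigl(a_\ell-(\ell+1)\Fr_\ell\bigr)=-\ell(\Fr_\ell^2-1)$. Also $\phi_\ell^2$ fixes $K(\nu/\ell)$, so that $c_{\nu/\ell}(\phi_\ell^2)\equiv b(\Fr_\ell^2-1)\tilde P_{\nu/\ell}$. Since $\Fr_\ell$ acts on $A$ as $\tau$ and $-\ell\equiv1\pmod M$, we obtain
\[
\tau\cdot c_\nu(\sigma_\ell)=c_{\nu/\ell}(\phi_\ell^2).
\]
The same computation for the conjugate systems shows that the $c_\nu$ satisfy \eqref{eq:fs}. So do the $d_\nu$, since $\sigma_\ell$ and $\phi_\ell^2$ lie in $G_{K[c]}$, where $d_\nu$ restricts to $\sum_{g\in\Gal(K[c]/L')}gc_\nu$.
\end{proof}

\begin{corollary}\label{cor:derivable}
For $y\in\cH(L)$, the class $b\,\delta y\in\Sel_M(E/L)$ is derivable.
\end{corollary}

\begin{proof}
Take $L'=K[c]\cap L$ in Proposition \ref{prop:derived}, and restrict the classes $d_\nu$ to $L$.
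\end{proof}

\section{On annihilators of Selmer groups}

\subsection{The basic identity}

\begin{theorem}\label{thm:key}
Let $\cS$ be the Selmer group of a self-dual Selmer structure, and let $\kappa\in\cS$ be derivable. For every functional $f$ on $\cS$ and every $s\in\cS$,
\[
2^8b^9\bigl(f(\kappa)\,s-f(s)\,\kappa\bigr)=0.
\]
\end{theorem}

\begin{proof}
For functionals $f,h$ on $\cS$, put $B(f,h):=f(\kappa)h(s)-h(\kappa)f(s)$. We shall show that $8\beta^3B(f,h)=0$ whenever $f$ and $h$ both have a sign. By \S\ref{ss:functionals}, it follows that $32\beta^3B(f,h)=0$ for all $f$ and $h$. This proves the theorem, because functionals separate points and $32\beta^3=2^8b^9$.

Let $f$ have sign $\eps$, and put $w:=(e_\eps,e_{-\eps})$. Recall that $w$ divides $2$.

\smallskip
\emph{Case 1: $h$ has sign $-\eps$.} By Lemma \ref{lem:cheb}, choose $\ell$ with $u_\ell=\beta(e_\eps\otimes f+e_{-\eps}\otimes h)$ on $\cS$. Lemma \ref{lem:duality}(a), applied to $\kappa_\ell$ and $\tau s$, gives
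\[
0=[\tau u_\ell\kappa,u_\ell(\tau s)]=\eps\beta^2w\bigl(f(\kappa)h(\tau s)^\iota+h(\kappa)f(\tau s)^\iota\bigr)=-\beta^2w\,B(f,h).
\]

\smallskip
\emph{Case 2: $h$ has sign $\eps$.} Choose $\ell$ with
\begin{equation}\label{eq:first}
u_\ell=\beta\,e_\eps\otimes f\qquad\text{on $\cS$.}
\end{equation}
Then $[e_\eps\otimes1,u_\ell\cS]=0$. By Lemma \ref{lem:duality}(b), there is a class $t\in\cS^\ell$ with $\partial_\ell t=e_\eps\otimes1$.

We define two functionals on $\cS^\ell$. The first is $r(x):=[\partial_\ell x,e_{-\eps}\otimes1]$. It has sign $-\eps$ by Lemma \ref{lem:duality}(c), it vanishes on $\cS$, and $r(t)=w$. The second is a functional $h'$ of sign $\eps$ that restricts to $2h$ on $\cS$; it exists by \S\ref{ss:functionals}. Choose a Kolyvagin prime $q\neq\ell$ with
\begin{equation}\label{eq:second}
u_q=\beta\bigl(e_\eps\otimes h'+e_{-\eps}\otimes r\bigr)\qquad\text{on $\cS^\ell$.}
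\end{equation}
In particular $u_q=2\beta\,e_\eps\otimes h$ on $\cS$. Let $\kappa_\ell,\kappa_q,\kappa_{\ell q}$ be as in Definition \ref{def:derivable}. By \eqref{eq:fs},
\begin{equation}\label{eq:residues}
r(\kappa_\ell)=\eps\beta w\,f(\kappa),\qquad\partial_q\kappa_q=2\eps\beta\,e_\eps\otimes h(\kappa).
\end{equation}

We first apply Lemma \ref{lem:duality}(a) to $\kappa_q$ and $t$. By \eqref{eq:second} and \eqref{eq:residues},
\begin{equation}\label{eq:cross}
[u_\ell\kappa_q,e_\eps\otimes1]=[\partial_q\kappa_q,u_qt]=2\eps\beta^2w\,h(\kappa)\,r(t)^\iota=2\eps\beta^2w^2\,h(\kappa).
\end{equation}
We then apply it to $\kappa_{\ell q}$ and $s':=\tau s$, and get
\[
[\tau u_q\kappa_\ell,u_qs']+[\tau u_\ell\kappa_q,u_\ell s']=0.
\]
By \eqref{eq:second} and \eqref{eq:residues}, the first term equals
\[
\bigl[-\eps\beta\,e_{-\eps}\otimes r(\kappa_\ell),\ 2\beta\,e_\eps\otimes h(s')\bigr]=2\beta^3w^2\,f(\kappa)\,h(s')^\iota.
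\]
By \eqref{eq:first} and \eqref{eq:cross}, the second term equals
\[
-\eps\beta\,[u_\ell\kappa_q,e_\eps\otimes1]\,f(s')^\iota=-2\beta^3w^2\,h(\kappa)\,f(s')^\iota.
\]
Since $h(s')^\iota=\eps h(s)$ and $f(s')^\iota=\eps f(s)$, we conclude that $2\beta^3w^2B(f,h)=0$.
\end{proof}

\subsection{Shafarevich--Tate groups}

With $b_p$ as in Proposition \ref{prop:image}, put
\[
C:=2^8\prod_{p\leq163}b_p^{10}.
\]
For a given curve $E$, we may omit the factor at any odd $p$ where $\bar\rho$ is surjective.

\begin{theorem}\label{thm:main}
Assume \textup{\textbf{(Unr)}}, and let $y\in\cH(L)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For all $M\geq1$, all $G$-equivariant maps $f:\Sel_M(E/L)\to(\Z/M\Z)[G]$ and all $s\in\Sel_M(E/L)$, we have $C\bigl(f(\delta y)s-f(s)\delta y\bigr)=0$.
\item For all $\varphi\in\Hom_G(E(L),\Z[G])$, the element $C\varphi(y)$ annihilates $\sha(E/L)$.
\end{enumerate}
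\end{theorem}

\begin{proof}
In (a) we may assume that $M$ is a power of a prime $p$. We then apply Theorem \ref{thm:key} to the class $b_p\,\delta y$, which is derivable by Corollary \ref{cor:derivable}.

For (b), take any prime power $M$. The map $\varphi$ induces a functional on $E(L)/ME(L)$, which extends to a functional $f$ on $\Sel_M(E/L)$. By (a), $C\varphi(y)$ maps $\Sel_M(E/L)$ into $\delta(E(L))$. So it annihilates $\sha(E/L)[M]$.
\end{proof}

\begin{corollary}
Assume \textup{\textbf{(Unr)}}, and let $y\in\cH(L)$ generate a free $\Z[G]$-module of rank one. If $\theta\in\Z[G]$ annihilates $E(L)/\Z[G]y$, then $C\theta$ annihilates $\sha(E/L)$.
\end{corollary}

\begin{proof}
Define $\varphi$ by $\theta P=\varphi(P)y$. Then $\varphi(y)=\theta$.
\end{proof}

\section{An application: anticyclotomic Selmer groups}\label{sec:app}

Let $K_n$ be the $n$-th layer of $K_\infty/K$, and let $G_n:=\Gal(K_n/K)$. We let $\Lambda$ act on a Pontryagin dual by $(\theta x)(s)=x(\theta s)$.

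\subsection{Passage to the limit}

Let $\cS_{n,m}\subset H^1(K_n,E[p^m])$ denote either the usual Selmer groups or the plus/minus Selmer groups recalled below. Let $\cX$ be the Pontryagin dual of $\varinjlim\cS_{n,m}$. Suppose that classes $\kappa_{n,m}\in\cS_{n,m}$ are compatible with corestriction in $n$ and with the maps $p:E[p^{m+1}]\to E[p^m]$.

An element $x\in\cX$ gives a homomorphism $\cS_{n,m}\to p^{-m}\Z/\Z\simeq\Z/p^m\Z$, and so a functional $f_x$ by \eqref{eq:functional}. The elements $f_x(\kappa_{n,m})\in(\Z/p^m\Z)[G_n]$ are compatible, and we write $\kappa(x)\in\Lambda$ for their limit. This defines a $\Lambda$-linear map $\kappa:\cX\to\Lambda$.

\begin{lemma}\label{lem:limit}
Suppose that an integer $C'$ satisfies $C'\bigl(f(\kappa_{n,m})s-f(s)\kappa_{n,m}\bigr)=0$ for all $n$, $m$, $f$ and $s$. Then $C'\kappa(x)x'=C'\kappa(x')x$ for all $x,x'\in\cX$. In particular $C'\kappa(\cX)$ annihilates $\ker\kappa$, and if $\kappa\neq0$ then $\ker\kappa=\cX_\tor$.
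\end{lemma}

\begin{proof}
For $s\in\cS_{n,m}$ we have $C'f_x(\kappa_{n,m})f_{x'}(s)=C'f_{x'}(\kappa_{n,m})f_x(s)$. So $C'\kappa(x)x'$ and $C'\kappa(x')x$ induce the same functional on every $\cS_{n,m}$, and they are equal. The remaining claims follow because $\Lambda$ is a domain.
\end{proof}

Suppose that $p$ is a prime of good ordinary reduction and that all primes dividing $N$ split in $K$. The regularized Heegner points of \cite{PR} form a trace-compatible sequence in the modules $\cH(K_n)\otimes\Z_p$, and so they define a map $\kappa$. Theorem \ref{thm:main} and Lemma \ref{lem:limit} give the following result, in which $p=2$ and Eisenstein primes are allowed.

\begin{theorem}\label{thm:ord}
In this situation, the ideal $C\kappa(\cX)$ annihilates the torsion submodule of the dual $\cX$ of $\Sel_{p^\infty}(E/K_\infty)$.
\end{theorem}

\subsection{Plus and minus Selmer groups}

From now on we assume \textbf{(Heeg)} and \textbf{(Tam)}. Let $v\mid p$. Following Kobayashi \cite{Kob}, let $\hat E^+(K_{n,v})$ be the group of points $P$ of the formal group such that $\Tr_{K_{n,v}/K_{j+1,v}}P$ is defined over $K_{j,v}$ for all even $j<n$. Define $\hat E^-(K_{n,v})$ in the same way with odd $j$.

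The local condition at $v$ consists of the classes in $H^1(K_{n,v},E[p^m])$ whose image in $H^1(K_{\infty,v},E[p^\infty])$ lies in $\bigcup_j\hat E^\pm(K_{j,v})\otimes\Q_p/\Z_p$. By results of B.~D.~Kim \cite{Kim07,Kim14}, recorded in \cite[Proposition 3.2]{HLV}, this subgroup is its own orthogonal complement. Together with the Kummer conditions away from $p$, it gives a self-dual Selmer structure. Its Selmer group is $\Sel^\pm_{p^m}(E/K_n)$, and $\cX^\pm$ is the dual of the direct limit of these groups.

\begin{lemma}\label{lem:ss}
The integer $b=1$ is adequate for $(E,K_n)$.
\end{lemma}

\begin{proof}
Inertia at $p$ maps onto a non-split Cartan subgroup of $\operatorname{Aut}(E[p])$, and $G_{\Q_p}$ maps onto its normalizer \cite[\S1.11]{Ser72}. This normalizer has order prime to $p$, and $p$ splits in $K$. So $G_{K_n}$ acts absolutely irreducibly. The commutator subgroup of the normalizer is the group of elements of norm one, which contains $-1$. It lies in $\bar\rho(G_{K[\infty]})$, and Lemma \ref{lem:one} applies.
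\end{proof}

In particular $E(K_\infty)[p]=0$. So for $n\leq n'$, restriction identifies $H^1(K_n,E[p^m])$ with the invariants of $\Gal(K_{n'}/K_n)$ in $H^1(K_{n'},E[p^m])$.

\subsection{Plus and minus Heegner classes}

The classes below are those of \cite{LV} and \cite{CW}, up to normalization. We construct them in a way that exhibits their derived classes.

The two primes above $p$ have the same inertia group in $\Gal(K[\infty]/K)$. Let $\gamma$ be a topological generator of its pro-$p$ part. By \textbf{(Heeg)}, $\gamma$ also generates $\Gal(K_\infty/K)$. In the polynomial ring $\Z[\gamma]$, put
\[
\Phi_j:=\sum_{i=0}^{p-1}\gamma^{ip^{j-1}},\qquad\omega_n:=\gamma^{p^n}-1,\qquad\eta_n:=(\gamma-1)\prod_{\substack{1\leq j\leq n\\ j\equiv n\ (2)}}\Phi_j.
\]
Let $y(c)\in E(K[c])$ be the usual Heegner points coming from $X_0(N)$. Since $a_p(E)=0$, the relations of \cite[\S3.1]{PR} give
\[
\Phi_j\,y(p^{j+1}\nu)=-y(p^{j-1}\nu)\qquad\text{for $j\geq1$ and $p\nmid\nu$.}
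\]
Moreover $\gamma$ fixes $y(p\nu)$ and $y(\nu)$. Put $z_n:=\Tr_{K[p^{n+1}]/K_n}y(p^{n+1})$. It follows that
\begin{equation}\label{eq:pm}
\eta_n\,y(p^{n+1}\nu)=0,\qquad\Phi_{n+2}\,z_{n+2}=-z_n.
\end{equation}

Given $n$ and $m$, choose $n'\geq n+2m$, even for the sign $+$ and odd for the sign $-$. For $j>n$ we have $\Phi_j\equiv p\pmod{\omega_n}$. So there is a unique $\theta\in(\Z/p^m\Z)[\gamma]$ with
\[
\omega_n\theta=(-1)^{\lfloor n'/2\rfloor}\eta_{n'}.
\]
By \eqref{eq:pm}, the class $\theta\,\delta z_{n'}\in H^1(K_{n'},E[p^m])$ is killed by $\omega_n$. It is therefore the restriction of a unique class
\[
\kappa^\pm_{n,m}\in H^1(K_n,E[p^m]).
\]
The second relation in \eqref{eq:pm} shows that this class does not depend on $n'$. Replacing $n+1$ by $n$ multiplies $\theta$ by $\Phi_{n+1}$, so the classes are compatible with corestriction. They are clearly compatible in $m$. If $n\equiv n'\pmod2$, then \eqref{eq:pm} also gives
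\begin{equation}\label{eq:recover}
(\omega_n/\eta_n)\,\kappa^\pm_{n,m}=(-1)^{\lfloor n/2\rfloor}\delta z_n.
\end{equation}

\begin{proposition}\label{prop:pm}
The class $\kappa^\pm_{n,m}$ lies in $\Sel^\pm_{p^m}(E/K_n)$ and is derivable.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:derived} with $b=1$ and $L'=K_{n'}$ to the Heegner system $y_\nu=y(p^{n'+1}\nu)$. By part (c) and \eqref{eq:pm}, $\eta_{n'}d_\nu=0$. So $\theta d_\nu$ descends to a class $\kappa_\nu\in H^1(K_n,E[p^m])$, and $\kappa_1=\kappa^\pm_{n,m}$. These classes inherit \eqref{eq:fs} from the $d_\nu$. It remains to check the local conditions at the primes $v\nmid\nu$.

Let $v\nmid p$. Then $K_{n'}/K_n$ is unramified at $v$, and the image of $\kappa_\nu$ in $H^1(K_{n,v},E)$ dies in this unramified $p$-extension. By Lang's theorem, the classes that die form the $H^1$ of the group of rational components of the N\'eron model over the extension. By \textbf{(Tam)}, that group has no $p$-torsion, since a $p$-group acting on a nontrivial $p$-group has nontrivial fixed points. Hence $\kappa_\nu$ lies in the Kummer image at $v$.

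Let $v\mid p$. As $E$ is supersingular, $E(K_{n',v})$ has the same pro-$p$ part as the formal group, and the latter is torsion-free. By part (c), $\theta d_\nu$ is locally the Kummer image of a point $P$ of the formal group with $\eta_{n'}P=0$. So $P$ has no component at the characters of order $p^{j+1}$ with $j\equiv n'\pmod2$. This means that $P\in\hat E^\pm(K_{n',v})$.
\end{proof}

Let $\kappa^\pm:\cX^\pm\to\Lambda$ be the map defined by the classes $\kappa^\pm_{n,m}$, and put $\fh^\pm:=\kappa^\pm(\cX^\pm)$.

\begin{theorem}\label{thm:pm}
Assume \textup{\textbf{(Heeg)}} and \textup{\textbf{(Tam)}}. Then $\kappa^\pm(x)x'=\kappa^\pm(x')x$ for all $x,x'\in\cX^\pm$. The ideal $\fh^\pm$ is nonzero, the kernel of $\kappa^\pm$ is $\cX^\pm_\tor$, and $\fh^\pm\cX^\pm_\tor=0$.
\end{theorem}

\begin{proof}
Since $p$ is odd, Theorem \ref{thm:key}, Lemma \ref{lem:ss} and Proposition \ref{prop:pm} show that Lemma \ref{lem:limit} applies with $C'=1$. By the theorem of Cornut and Vatsal \cite{Cor,Vat,CV}, the point $z_n$ has infinite order for all large $n$. By \eqref{eq:recover}, some $\kappa^\pm_{n,m}$ is nonzero. It stays nonzero in the direct limit, because $E(K_\infty)[p]=0$. Hence $\kappa^\pm\neq0$.
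\end{proof}

\subsection{Congruent elliptic curves}

Let $E_1$ and $E_2$ have square-free conductors, satisfy \textbf{(Heeg)} and \textbf{(Tam)}, and have $E_1[p]\simeq E_2[p]$ as $G_\Q$-modules. By \cite[Proposition 6.2]{HLV}, there is an isomorphism $\cX^\pm(E_1)/p\simeq\cX^\pm(E_2)/p$ of modules over $\Lambda/p=\F_p[\![X]\!]$, where $X=\gamma-1$. By the control theorem \cite[Lemma 3.7 and Proposition 3.9]{HLV}, the minimal number of generators of this module is $d:=\dim_{\F_p}\Sel_p(E_1/K)$.

\begin{corollary}\label{cor:cong}
Suppose that the image of $\fh^\pm(E_1)$ in $\F_p[\![X]\!]$ is the nonzero ideal $(X^e)$. Then $\cX^\pm(E_2)_\tor$ is generated over $\Z_p$ by at most $(d-1)e$ elements. In particular, its $\mu$-invariant is zero and its $\lambda$-invariant is at most $(d-1)e$.
\end{corollary}

\begin{proof}
Reduce the identity of Theorem \ref{thm:pm} for $E_1$ modulo $p$. It shows that the kernel $Y$ of the nonzero map $\cX^\pm(E_1)/p\to\F_p[\![X]\!]$ is killed by $X^e$. So $\cX^\pm(E_1)/p\simeq\F_p[\![X]\!]\oplus Y$, the module $Y$ has $d-1$ generators, and $\dim_{\F_p}Y\leq(d-1)e$.

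By Theorem \ref{thm:pm} for $E_2$, the module $\cX^\pm(E_2)_\tor/p$ injects into $\cX^\pm(E_2)/p$ with cokernel $\fh^\pm(E_2)/p\fh^\pm(E_2)$. This cokernel has rank one over $\F_p[\![X]\!]$. So $\cX^\pm(E_2)_\tor/p$ is torsion and embeds in $Y$. We conclude by Nakayama's lemma.
\end{proof}

\end{document}
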